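\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{exa}{Example}
\newtheorem*{rem}{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ceil}[1]{\lceil#1\rceil}
\newcommand{\Ft}{\widetilde F}
\newcommand{\Ht}{\widetilde H}

\title{Spectral numbers of a hypersurface singularity\\
and of its hyperplane sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The whole spectrum of an isolated hypersurface singularity is compared
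with that of a hyperplane section. The comparison is governed by the
polar quotients, and its first term is Teissier's conjecture on minimal
exponents. As a consequence, the spectrum gives sharp upper bounds for
the multiplicity. We also show that, from three variables on, it does
not determine the multiplicity.
\end{abstract}

The jumping numbers less than $1$ of an isolated hypersurface
singularity form the beginning of its spectrum (see \cite{Bu}). For a
unibranch plane curve they are given by an explicit formula
\cite{Ja,Na}, with one group of numbers for each relevant divisor, that
is, for each polar quotient \cite{Me}. Polar quotients make sense in
every dimension. There they are known to control the smallest spectral
number, by a conjecture of Teissier proved in \cite{DM}.

We show that they control all the spectral numbers. Let $f$ be a germ in
$n\geq2$ variables, let $g$ be its restriction to a hyperplane, and
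suppose that both have an isolated critical point. Arrange the two
multisets
\[
 \Sp(f)\sqcup\Sp(g)=\{a_1\leq\dots\leq a_M\},\qquad
 \Sp(f)\sqcup(\Sp(g)+1)=\{b_1\leq\dots\leq b_M\}
\]
in increasing order. If $q_{\min}$ and $q_{\max}$ are the extreme polar
quotients, then
\begin{equation}\label{eq:main}
 \frac1{q_{\max}}\ \leq\ b_i-a_i\ \leq\ \frac1{q_{\min}}
 \qquad\text{for every }i.
\end{equation}
More precisely, the vector $(b_i-a_i)$ is an average of permutations of
the list of inverse polar quotients (Theorem~\ref{th:main}).

Suppose that $f$ has multiplicity $\nu$. It follows that consecutive
spectral numbers differ by at most $1/\nu$, and that each half-open
interval of length $1/\nu$ contains at least as many spectral numbers of
$f$ as of $x_1^\nu+\dots+x_n^\nu$. One may then ask whether $\nu$ can be
read off the spectrum, as it can for a unibranch curve. The answer is
negative for every $n\geq3$ (Theorem~\ref{th:iso}). For instance,
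\begin{equation}\label{eq:pair}
\begin{aligned}
 &x^3y^3+z^5+x^2z^2+x^{40}+y^{8}z^4+y^{80},\\
 &x^3y^3+z^5+x^2z^4+x^{40}+y^{24}z^2+y^{80}
\end{aligned}
\end{equation}
have the same spectrum and have multiplicities $4$ and $5$.

To obtain (\ref{eq:main}) we twist the vanishing cohomology by $z^\beta$,
where $z$ is an equation of the hyperplane. As $\beta$ goes from $0$ to
$1$, the twisted spectrum moves continuously from $(a_i)$ to $(b_i)$.
Each number moves at a speed read from an exceptional divisor, and a
Chern class computation shows that only the inverse polar quotients
occur as speeds. Hodge theory enters through
Proposition~\ref{p:twist}, which makes the multiplicities nonnegative and
identifies the two ends of the motion.

Notation and quoted results are collected in \S\,\ref{s:prel}.
Theorem~\ref{th:main} is proved in \S\,\ref{s:main}, and the multiplicity
is the subject of \S\,\ref{s:mult}. The proof of
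Proposition~\ref{p:twist} is postponed to \S\,\ref{s:proof}.

The case $i=1$ of (\ref{eq:main}) contains the conjecture of Teissier
\cite{Te2}. Loeser \cite{Lo} proved that conjecture with the
\L ojasiewicz exponent rounded up, Elduque and Musta\c t\u a \cite{EM}
proved it for log canonical thresholds, and Dirks and Musta\c t\u a
\cite{DM} proved it in general. The opposite bound for $i=1$ and a general
hyperplane is also in \cite{Lo,DM}. The idea of passing to a cyclic cover
branched along the hyperplane comes from this line of work. Our walls are
analogues of the faces of quasi-adjunction of \cite{CL}. The
semicontinuity theorem \cite{St2} compares $f$ with the Fermat singularity
on intervals of length $1$, but not on shorter ones.

Plane curves with the same spectrum and different topology were found in
\cite{SSS}. Kerner \cite{Ke} gives cut-and-paste relations between
spectra of plane curves, and states that the spectrum of such a curve
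determines its multiplicity. In a $\mu$-constant family the multiplicity
is constant \cite{FP}. Homeomorphic germs of different multiplicities, in
four or more variables, were announced recently in \cite{OA}. We have not
examined the spectra of those germs, and we do not claim that the germs
of Theorem~\ref{th:iso} are homeomorphic.

\section{Preliminaries and notation}\label{s:prel}

\subsection{Log resolutions and the spectrum}

Let $h:(\CC^n,0)\to(\CC,0)$ have an isolated critical point, with Milnor
fibre $F_h$. The spectrum $\Sp(h)$ consists of $\mu(h)$ rational numbers
in $(0,n)$, the number $\alpha$ being counted
\[
 \dim\operatorname{Gr}_F^{\lfloor n-\alpha\rfloor}
 \widetilde H^{n-1}(F_h,\CC)_{\exp(-2\pi i\alpha)}
\]
times. We identify a multiset with the sum of the corresponding powers
$t^\alpha$. The spectrum is symmetric about $n/2$ and is multiplicative
for sums of germs in disjoint variables \cite{St1,SS}. If a finite linear
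group preserves $h$, then each isotypic component of the cohomology has a
spectrum of its own. The Thom--Sebastiani isomorphism is natural, so
replacing $h$ by $h+w^2$ multiplies each of these spectra by $t^{1/2}$.

All our log resolutions $Y$ are projective over a small ball and are
isomorphisms outside the origin. Functions are pulled back to $Y$ without
change of notation. If $D_h$ is the support of $\dv h$ on $Y$, then
\[
 \Ee_h=\Omega^1_Y(\log D_h)\big/\Oo_Y\,\tfrac{dh}{h}
\]
is locally free of rank $n-1$. For $0<s<1$, let $W$ be the sum of the
components on which $s\dv h$ has an integer coefficient. These components
are exceptional. Steenbrink's description of the Hodge filtration
\cite[\S\S\,2--3]{St1} shows that, for $0\leq p\leq n-1$, the multiplicity
of $s+p$ in $\Sp(h)$ is
\begin{equation}\label{eq:steenbrink}
 (-1)^p\,\chi\big(\Lambda^{n-1-p}\Ee_h\otimes\Oo_W(-\ceil{s\dv h})\big).
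\end{equation}
Indeed, $H^p$ of this sheaf is the corresponding graded piece of the
vanishing cohomology, and its other cohomology groups vanish. The
identification is natural. Hence, on an equivariant resolution,
(\ref{eq:steenbrink}) also holds for each isotypic component.

\subsection{Polar quotients}

Let $n\geq2$ and let $(x_1,\dots,x_{n-1},z)$ be coordinates. Suppose that
$f$ and $g=f|_{z=0}$ have isolated critical points at the origin, with
Milnor numbers $\mu$ and $\mu'$. The \emph{polar curve} is the complete
intersection
\[
 \Gamma=\{\partial f/\partial x_1=\dots=\partial f/\partial x_{n-1}=0\}.
\]
Write $\Gamma=\sum_j\Gamma_j$, each branch being repeated according to
its multiplicity. On $\Gamma_j$ we have $df=\partial_zf\,dz$, so
$\ord f=\ord z+\ord\partial_zf$. Therefore
\[
 \sum_j(\Gamma_j\cdot z)=\mu',\qquad
 \sum_j(\Gamma_j\cdot f)=\mu+\mu'=:M,
\]
and the \emph{polar quotients}
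$q_j=(\Gamma_j\cdot f)/(\Gamma_j\cdot z)$ are greater than $1$
(see \cite{Te1}). If $\theta$ is the least exponent such that
$|\nabla f|\geq\mathrm{const}\cdot|(x,z)|^\theta$ near the origin, the
same identity gives $q_j\leq\theta+1$.

The \emph{polar vector} $v\in\RR^M$ is the list of the numbers $1/q_j$,
each one written $(\Gamma_j\cdot f)$ times.

\section{Spectral numbers and polar quotients}\label{s:main}

We keep the hypotheses of \S\,1.2. The hyperplane $z=0$ need not be
general.

\begin{thm}\label{th:main}
Let $a_1\leq\dots\leq a_M$ be the exponents of $\Sp(f)+\Sp(g)$, and let
$b_1\leq\dots\leq b_M$ be those of $\Sp(f)+t\Sp(g)$. Then
$(b_1-a_1,\dots,b_M-a_M)$ is a convex combination of the vectors obtained
by permuting the entries of the polar vector. In particular
{\rm(\ref{eq:main})} holds.
\end{thm}

We first introduce the twisted spectrum. Let $\beta=k/d\in(0,1)$ be a
fraction in lowest terms. The germ $f_d(x,u)=f(x,u^d)$ has an isolated
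critical point, since $f$ and $g$ do. The $d$-th roots of unity act on its
Milnor fibre by $u\mapsto\zeta u$. Let $\Sp_\beta(f)$ be the spectrum of
the part of the cohomology on which $\zeta$ acts, by pull-back, as
$\zeta^k$.

Outside the origin $\dv(fz)$ has simple normal crossings, so we can fix a
log resolution $Y$ of $fz$. Write
\[
 \dv f=\Ft+\sum_iN_iE_i,\qquad \dv z=\Ht+\sum_ik_iE_i,
\]
where the $E_i$ are exceptional and $N_i,k_i>0$. Let
$D=\Ft+\Ht+\sum E_i$ and
$\Ee=\Omega_Y^1(\log D)/\Oo_Y\frac{df}f$. The sheaf $\Ee$ is locally free
of rank $n-1$. For real numbers $0<s<1$ and $0\leq\beta\leq1$, set
\[
 Z(s,\beta)=\Ft+\sum_i\ceil{sN_i-\beta k_i}E_i,\qquad
 W(s,\beta)=\sum_{sN_i-\beta k_i\in\ZZ}E_i,
\]
\[
 e_p(s,\beta)=(-1)^p\,\chi\big(\Lambda^{n-1-p}\Ee\otimes
 \Oo_{W(s,\beta)}(-Z(s,\beta))\big),
\]
and define the finite sum
\[
 \Sigma_\beta=\sum_{0<s<1}\ \sum_{p=0}^{n-1}e_p(s,\beta)\,t^{s+p}.
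\]
For a sum $P$ of real powers of $t$, let $P^\circ$ be the sum of its
terms with non-integral exponent.

\begin{pro}\label{p:twist}
For every rational $\beta\in(0,1)$ we have
$\Sigma_\beta=\Sp_\beta(f)^\circ$. Moreover,
\[
 \Sigma_0=(\Sp(f)+\Sp(g))^\circ,\qquad
 \Sigma_1=(\Sp(f)+t\Sp(g))^\circ .
\]
\end{pro}

\noindent\emph{Proof of Theorem~\ref{th:main}.}
Call \emph{walls} the finitely many lines $sN_i-\beta k_i=l$, with
$l\in\ZZ$, that meet the square $[0,1]^2$. Along such a wall
$ds/d\beta=k_i/N_i$; this positive number is its \emph{speed}. Let
$B_f$ be the finite subset of $[0,1]$ consisting of $0$, $1$, and the
$\beta$-coordinates of the points of the square where a wall meets
another wall or one of the lines $s=0,\frac12,1$.

Over a component of $[0,1]\smallsetminus B_f$, the divisors $Z$ and $W$
are constant along each wall. So, on that component,
\begin{equation}\label{eq:affine}
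 \Sigma_\beta=\sum_\lambda c_\lambda\,t^{\lambda(\beta)},
\end{equation}
where the $c_\lambda$ are constant integers and the $\lambda$ are affine
functions with disjoint graphs. The derivative of each $\lambda$ is the
speed of its wall. In particular $\Sigma_\beta$ has one-sided limits at
every point of $[0,1]$. We need two lemmas, one on these limits and one
on the speeds.

\begin{lem}\label{l:limit}
If $P$ is a one-sided limit of $\Sigma_\beta$ at $\beta_0\in[0,1]$, then
$P^\circ=\Sigma_{\beta_0}$.
\end{lem}

\begin{proof}
Let $0<s_1<s_2<1$ be such that $(s_1,\beta_0)$ and $(s_2,\beta_0)$ lie on
no wall. For $\beta$ near $\beta_0$, the divisors $Z_1=Z(s_1,\beta)$ and
$Z_2=Z(s_2,\beta)$ do not depend on $\beta$. Since
$Z(s+\epsilon,\beta)=Z(s,\beta)+W(s,\beta)$ for small $\epsilon>0$,
additivity of $\chi$ gives
\[
 \sum_{s_1<s<s_2}e_p(s,\beta)
 =(-1)^p\chi\big(\Lambda^{n-1-p}\Ee\otimes\Oo_Y(-Z_1)/\Oo_Y(-Z_2)\big).
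\]
The right-hand side does not depend on $\beta$. It remains to take for
$(s_1,s_2)$ a small interval around a given point of $(0,1)$.
\end{proof}

\begin{lem}\label{l:speed}
Let $\beta\notin B_f$ and $q>0$. In {\rm(\ref{eq:affine})}, the sum of the
$c_\lambda$ with $\lambda'=1/q$ equals
$\sum_{q_j=q}(\Gamma_j\cdot f)$.
\end{lem}

\begin{proof}
The Chern character of $\sum_p(-1)^p\Lambda^{n-1-p}\Ee$ is
$c_{n-1}(\Ee)$ plus terms of higher degree. The sheaf $\Oo_W(-Z)$ is a
successive extension of line bundles on the components of $W$, which have
dimension $n-1$. So Riemann--Roch gives
\begin{equation}\label{eq:RR}
 \sum_pe_p(s,\beta)=c_{n-1}(\Ee)\cdot W(s,\beta).
\end{equation}
Each $E_i$ occurs in $W(s,\beta)$ for exactly $N_i$ values of
$s\in(0,1)$, and the components of a given $W(s,\beta)$ all have the same
ratio $N_i/k_i$. Hence the sum to be computed is
\[
 c_{n-1}(\Ee)\cdot F_q,\qquad\text{where}\quad
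 F_q=\sum_{N_i/k_i=q}N_iE_i .
\]

Consider the section $\sigma$ of $\Ee$ given by $dz/z$. It vanishes where
$\frac{df}f\wedge\frac{dz}z$ vanishes as a section of
$\Omega^2_Y(\log D)$. Outside the exceptional locus its zero scheme is
therefore $\Gamma$. Suppose that a point lies on two components of $D$
whose vectors $(\ord f,\ord z)$ are not proportional. Then the residues
of $df/f$ and $dz/z$ are independent, so $\sigma$ does not vanish at that
point.

Thus the zeros of $\sigma$ on the exceptional locus split into disjoint
compact sets $K_q$, where $K_q$ meets no component of $D$ other than
those of $F_q$. Near $K_q$ we have $\dv f=F_q=q\dv z$. It follows that the
strict transform of $\Gamma_j$ meets the exceptional locus in $K_{q_j}$.

The localized top Chern class of $\sigma$ \cite[\S\,14.1]{Fu} is
represented by a $1$-cycle $\widetilde\Gamma+\sum_qC_q$, where
$\widetilde\Gamma$ is the strict transform of $\Gamma$ and $C_q$ is
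supported on $K_q$. The divisor $F_q$ misses $K_{q'}$ for $q'\neq q$. It
is principal near the compact cycle $C_q$, so $F_q\cdot C_q=0$. Hence
\[
 c_{n-1}(\Ee)\cdot F_q=F_q\cdot\widetilde\Gamma
 =\sum_{q_j=q}(\Gamma_j\cdot f).\qedhere
\]
\end{proof}

\noindent\emph{End of the proof of Theorem~\ref{th:main}.}
Lemma~\ref{l:limit} says nothing about integral exponents. To reach them,
we apply the same construction to $\hat f=f+w^2$ and the hyperplane
$z=0$, obtaining sums $\hat\Sigma_\beta$. Put $B=B_f\cup B_{\hat f}$.

For rational $\beta\in(0,1)$ we have
$\Sp_\beta(\hat f)=t^{1/2}\Sp_\beta(f)$. If moreover $\beta\notin B$,
then no wall passes through $(\frac12,\beta)$. By
Proposition~\ref{p:twist}, neither of the two spectra has an exponent in
$\frac12+\ZZ$. Consequently neither has an exponent in $\ZZ$, and
\[
 \Sigma_\beta=\Sp_\beta(f),\qquad
 \hat\Sigma_\beta=t^{1/2}\Sigma_\beta .
\]
Rational numbers being dense, all the $c_\lambda$ in (\ref{eq:affine})
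are nonnegative, and the second equality holds for all real
$\beta\notin B$.

Let $\beta_0\in(0,1)$ and let $\Delta$ be the difference of the two
one-sided limits of $\Sigma_\beta$ at $\beta_0$. Lemma~\ref{l:limit},
applied to $f$ and to $\hat f$, shows that both $\Delta$ and
$t^{1/2}\Delta$ have only integral exponents. Hence $\Delta=0$. By
Proposition~\ref{p:twist}, the same argument applies to
\[
 \lim_{\beta\to0}\Sigma_\beta-\Sp(f)-\Sp(g)
 \qquad\text{and}\qquad
 \lim_{\beta\to1}\Sigma_\beta-\Sp(f)-t\Sp(g),
\]
so these differences vanish too.

Thus the exponents of $\Sigma_\beta$ for $\beta\notin B$, listed in
increasing order, extend to a continuous piecewise affine path
$\alpha:[0,1]\to\RR^M$ with $\alpha(0)=(a_i)$ and $\alpha(1)=(b_i)$. By
Lemma~\ref{l:speed}, $\alpha'(\beta)$ is a permutation of the polar vector
for every $\beta\notin B$. Integrating over $[0,1]$ ends the proof.
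\qed

\begin{exa}
The branch $(x^3-y^2)^2-4x^5y-x^7=0$ has semigroup
$\langle4,6,13\rangle$. By \cite{Na}, its jumping numbers less than $1$
are $\frac5{12},\frac{11}{12}$ and
$\frac{15}{26},\frac{17}{26},\dots,\frac{25}{26}$. For a general line,
$\Sp(g)=\{\frac14,\frac12,\frac34\}$, and the polar vector consists of
$\frac{26}{156}$ written six times and $\frac{24}{156}$ written thirteen
times. The numbers $156(b_i-a_i)$ are
\[
 26,25,24,24,24,24,26,24,24,26,24,24,26,24,24,24,24,25,26 .
\]
Both bounds in (\ref{eq:main}) are attained. The entries $25$ show that
the average in the theorem cannot be replaced by a single permutation.
\end{exa}

If there is only one polar quotient $q$, then $b_i=a_i+1/q$ for all $i$,
and the theorem becomes the formula
$\Sp(f)=\Sp(g)\,(t^{1/q}-t)/(1-t^{1/q})$. In general it gives the
following estimates, in which $\alpha_1$ denotes the smallest spectral
number.

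\begin{cor}\label{c:intervals}
For every $r\in\RR$ and every $q$ with $1\leq q\leq q_{\min}$,
\[
 \#\big(\Sp(f)\cap(r-\tfrac1q,r]\big)\ \geq\
 \#\big(\Sp(g)\cap(r-1,r-\tfrac1q]\big).
\]
For $q\geq q_{\max}$ the opposite inequality holds. Furthermore,
\[
 \alpha_1(g)+\frac1{\theta+1}\leq\alpha_1(g)+\frac1{q_{\max}}
 \leq\alpha_1(f)\leq\alpha_1(g)+\frac1{q_{\min}} .
\]
\end{cor}

\begin{proof}
If $q\leq q_{\min}$, then $b_i\leq a_i+1/q$ for all $i$, and so
$\#\{b_i\leq r\}\geq\#\{a_i\leq r-1/q\}$. This is the first inequality.
The case $q\geq q_{\max}$ is symmetric. Finally, $0<b_1-a_1<1$ forces
$a_1=\alpha_1(g)$ and $b_1=\alpha_1(f)$.
\end{proof}

\begin{cor}
Let $I\subset\RR/\ZZ$ be an arc $[r,r+\ell)$ with $\ell\leq1$. The number
of spectral numbers of $f$ whose class lies in $I$ differs from $\ell\mu$
by at most $2\mu^{1-1/n}$. So, for fixed $n$, the eigenvalues of the
monodromy become equidistributed as $\mu\to\infty$.
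\end{cor}

\begin{proof}
Take a general hyperplane and $\beta\notin B$. The exponents of speed
$1/q$ define a positive measure on $\RR/\ZZ$; let $d_q$ be its mass. By
(\ref{eq:RR}) it is a linear combination of uniform measures on cosets of
the groups $\frac1{N_i}\ZZ/\ZZ$ with $k_i/N_i=1/q$. It therefore gives
mass $d_q/q$ to each half-open arc of length $1/q$. Hence the mass of $I$
differs from $\ell d_q$ by at most $d_q/q$.

By Lemma~\ref{l:speed}, $\sum d_q=\mu+\mu'$ and $\sum d_q/q=\mu'$. Let
$\beta$ decrease to $0$. The number of $a_i$ in $I$ then differs from
$\ell(\mu+\mu')$ by at most $\mu'$. Removing $\Sp(g)$ costs at most
$\mu'$ more, and $\mu'\leq\mu^{1-1/n}$ by \cite{Te3}.
\end{proof}

\section{Consequences of Theorem~\ref{th:main} in terms of the
multiplicity}\label{s:mult}

\begin{thm}\label{th:mult}
Let $f$ have an isolated critical point of multiplicity $\nu$ at
$0\in\CC^n$.
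\begin{enumerate}
\item[\rm(i)] Every interval $(r-1/\nu,r]$ contains at least as many
spectral numbers of $f$ as of $x_1^\nu+\dots+x_n^\nu$.
\item[\rm(ii)] Two consecutive spectral numbers of $f$ differ by at most
$1/\nu$.
\end{enumerate}
\end{thm}

\begin{proof}
Both statements are clear for $n=1$, and we use induction on $n$. Take a
log resolution of $f$ that dominates the blow-up of the origin, and let
$z$ be a general linear form. By Bertini's theorem it is also a log
resolution of $fz$, and $k_i$ is the order of the maximal ideal along
$E_i$. So $N_i\geq\nu k_i$, and $q_{\min}\geq\nu$ by
Lemma~\ref{l:speed}. Also, $g$ has multiplicity $\nu$.

By Corollary~\ref{c:intervals}, the interval $(r-1/\nu,r]$ contains at
least as many spectral numbers of $f$ as $J=(r-1,r-1/\nu]$ contains
spectral numbers of $g$. Now $J$ is the disjoint union of the translates
of $(r-1/\nu,r]$ by $-1/\nu,\dots,-(\nu-1)/\nu$. Induction and the
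Thom--Sebastiani formula give (i).

Suppose that $\alpha<\alpha'$ are consecutive spectral numbers of $f$
with $\alpha'-\alpha>1/\nu$, and take $r=\alpha+1/\nu$. Then $J$ contains
no spectral number of $g$. We have $\alpha_1(g)<\alpha_1(f)\leq r-1/\nu$.
By symmetry, the largest spectral number of $g$ exceeds
$\alpha'-1>r-1$. So $\Sp(g)$ has elements on both sides of $J$, and hence
a gap longer than $1-1/\nu\geq1/\nu$. This contradicts the induction
hypothesis.
\end{proof}

Both statements are sharp for homogeneous germs. The spectrum thus bounds
the multiplicity from above, but it does not determine it.

\begin{thm}\label{th:iso}
Let $n\geq3$, and let $m$ and $e$ be integers with $2m<e<3m$. There are
two isolated hypersurface singularities in $\CC^n$ with the same spectrum
and with multiplicities $2m$ and $e$. For $n\geq4$ there are also two
with the same spectrum, with multiplicities $2$ and $3$, and with
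different coranks.
\end{thm}

The germs will be convenient and Newton non-degenerate. For such a germ
$h$ in $n$ variables, let $\phi_h$ be the homogeneous function on
$\RR^n_{\geq0}$ that equals $1$ on the Newton boundary. It is the minimum
of the linear forms that define the compact facets. For
$I\subset\{1,\dots,n\}$, let $P_I=\sum t^{\phi_h(v)}$, the sum being over
the $v\in\NN^n$ with support exactly $I$. By \cite{Ko,St1,Sa},
\begin{equation}\label{eq:newton}
 \Sp(h)=\sum_I(-t)^{n-|I|}(1-t)^{|I|}P_I .
\end{equation}
If $n=2$, we write $Q(h)$ for $P_{\{1,2\}}$.

\begin{lem}\label{l:glue}
Let $h_1(x_1,z),\dots,h_r(x_r,z)$ be convenient germs with
$h_i(0,z)=z^e$. Suppose that the edge of the Newton polygon of $h_i$ at
$(0,e)$ lies on the line through $(A_i,0)$. Assume that either $r=2$ and
$c\geq1$, or $r=3$ and $c=1$, and that $\sum1/A_i<1/c$. Let $f$ be a
non-degenerate germ whose monomials are $(x_1\cdots x_r)^c$ and those of
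the $h_i$. Then $\Sp(f)$ depends only on $r$, $c$, $e$, the orders of the
$h_i(x_i,0)$, and $\sum_iQ(h_i)$.
\end{lem}

\begin{proof}
Let $L=(u_1,\dots,u_r,w)$ be the linear form that equals $1$ on a compact
facet. Then $w\geq1/e$. If the facet contains an exponent $(j,k)$ of
$h_i$ with $j>0$, then $u_ij+wk=1\leq j/A_i+k/e$, so $u_i\leq1/A_i$. This
cannot happen for all $i$, because $L\geq1$ at $V=(c,\dots,c,0)$. Since
the facet lies in no coordinate hyperplane, it must contain $V$. Therefore
\[
 \phi_f\big(v+(1,\dots,1,0)\big)=\phi_f(v)+1/c .
\]

For $J\subset\{1,\dots,r\}$ put $U_J=(1-t)P_{J\cup\{z\}}-tP_J$, and let
$C=\sum_{j\geq1}t^{j/c}$. The last identity shows that
$U_{\{1,\dots,r\}}=C\sum_JU_J$, the sum being over the proper subsets.
So (\ref{eq:newton}) becomes
\[
 \Sp(f)=\sum_{J\subsetneq\{1,\dots,r\}}
 \Big[(-t)^{r-|J|}(1-t)^{|J|}+(1-t)^rC\Big]U_J .
\]
If $r=3$ and $c=1$, the bracket vanishes for $|J|=2$. In both cases only
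the terms with $|J|\leq1$ remain. The series $U_\emptyset$ depends only on
$e$. Finally $U_{\{i\}}=(1-t)Q(h_i)-tP_{\{i\}}$, and $P_{\{i\}}$ depends
only on the order of $h_i(x_i,0)$.
\end{proof}

\begin{lem}\label{l:relation}
Let $m\geq1$ and $e>2m$, let $b$ be a positive multiple of $2m$, and put
$K=eb$. Set
\begin{align*}
 h_1&=z^e+x^mz^m+x^K,& h_2&=z^e+y^{(e-2m)b}z^{2m}+y^{2K},\\
 h_1'&=z^e+x^mz^{2m}+x^K,& h_2'&=z^e+y^{(e-m)b}z^{m}+y^{2K}.
\end{align*}
Then $Q(h_1)+Q(h_2)=Q(h_1')+Q(h_2')$.
\end{lem}

\begin{proof}
In each germ all three exponents are vertices of the Newton polygon. For
lattice vectors $V$ and $V'$, let $S(V,V')=\sum t^{L(v)}$, where $v$ runs
over the lattice points of the open cone that they span, and $L$ is the
linear form with $L(V)=L(V')=1$. This series is invariant under
$\mathrm{GL}_2(\ZZ)$. Put
\[
 T(A,A')=S\big((0,A),(A',0)\big)=\sum_{k,l\geq1}t^{k/A+l/A'},\qquad
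 O=\sum_{k,l\geq1\text{ odd}}t^{k/2m+l/2K}.
\]

The shear $(j,k)\mapsto(j,k+j)$ fixes $(0,e)$ and sends $(m,m)$ to
$(m,2m)$. So the rays through the middle vertices, and the cones above
these rays, contribute equally to $Q(h_1)$ and $Q(h_1')$. The remaining
cone of $h_1$ contributes $T(m,K)$. On the remaining cone of $h_1'$ the
linear form is $k/2m+l/2K$, where $l=2j-k$. Here $k$ and $l$ are
arbitrary positive integers of the same parity, so this cone contributes
$T(m,K)+O$. Hence $Q(h_1')-Q(h_1)=O$.

The middle vertices $V$ of $h_2$ and $V'$ of $h_2'$ lie on the segment
from $(0,e)$ to $(K,0)$. Therefore
\[
 Q(h_2)=T(e,K)-S\big(V,(K,0)\big)+S\big(V,(2K,0)\big),
\]
and likewise for $h_2'$ and $V'$. Since $2m$ divides $b$, shears fixing
the horizontal axis send $V$ to $(0,2m)$ and $V'$ to $(0,m)$. By
inclusion and exclusion,
\[
 Q(h_2)-Q(h_2')=T(2m,2K)-T(2m,K)-T(m,2K)+T(m,K)=O.\qedhere
\]
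\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:iso}]
Let $c=\ceil{e/2}$ and consider
\[
 (xy)^c+h_1+h_2-z^e\qquad\text{and}\qquad(xy)^c+h_1'+h_2'-z^e .
\]
Their multiplicities are $2m$ and $e$. For both germs
$1/A_1\leq1/m-1/e$ and $A_2=K$. Since $1/e+1/c>3/(e+1)\geq1/m$, the
inequality of Lemma~\ref{l:glue} holds when $b$ is large. The proof of
that lemma shows that the compact facets are the triangles joining
$(c,c,0)$ to the edges of the two Newton polygons. They contain no
exponents besides their vertices, so the germs are non-degenerate. By the
two lemmas they have the same spectrum. For $n>3$, add the $e$-th powers
of the other variables. The pair (\ref{eq:pair}) is the case $m=2$, $e=5$,
$b=8$.

For the last assertion, use Lemma~\ref{l:relation} with $m=1$, $e=3$,
$b=2$, and Lemma~\ref{l:glue} with $r=3$ and $h_3=z^3+u^7$. The required
inequality is $\frac23+\frac16+\frac17<1$. Thus germs with the monomials
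of
\[
\begin{aligned}
 &xyu+z^3+u^7+xz+x^6+y^2z^2+y^{12},\\
 &xyu+z^3+u^7+xz^2+x^6+y^4z+y^{12},
\end{aligned}
\]
and with general coefficients, have the same spectrum. Their
multiplicities are $2$ and $3$, and their coranks are $2$ and $4$. For
$n>4$, add the cubes of the other variables.
\end{proof}

\section{The proof of Proposition~\ref{p:twist}}\label{s:proof}

We treat the two ends first. The variety $Y$ is a log resolution of $f$,
and $\Ht$ is a log resolution of $g$ on which
$\dv g=(\dv f)|_{\Ht}$. Near an exceptional point of $\Ht$ there are
coordinates in which $\Ht=\{y_n=0\}$ and $f$ is a monomial in
$y_1,\dots,y_{n-1}$. In these coordinates one checks that residue and
restriction along $\Ht$ give exact sequences
\begin{gather}
 0\to\Lambda^a\Ee_f\to\Lambda^a\Ee\to\Lambda^{a-1}\Ee_g\to0,
 \label{eq:res}\\
 0\to\Lambda^a\Ee\otimes\Oo_Y(-\Ht)\to\Lambda^a\Ee_f\to\Lambda^a\Ee_g\to0.
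 \label{eq:restr}
\end{gather}
Put $W=W(s,0)$ and $Z=Z(s,0)=\ceil{s\dv f}$. Since $\Ht$ is not a
component of $W$, both sequences remain exact after tensoring with
$\Oo_W(-Z)$. Take $a=n-1-p$.

By (\ref{eq:res}) and (\ref{eq:steenbrink}), $e_p(s,0)$ is the
multiplicity of $s+p$ in $\Sp(f)+\Sp(g)$. This is the formula for
$\Sigma_0$.

Next, $W(s,1)=W$ and $Z(s,1)=Z+\Ht-\dv z$, so
$\Oo_Y(-Z(s,1))\simeq\Oo_Y(-Z-\Ht)$. By (\ref{eq:restr}) and
(\ref{eq:steenbrink}), $e_p(s,1)$ is the multiplicity of $s+p$ in
$\Sp(f)$ plus that of $s+p-1$ in $\Sp(g)$. This is the formula for
$\Sigma_1$.

Now let $\beta=k/d$ with $0<k<d$. Normalize the cyclic cover $u^d=z$ of
$Y$. It is branched only along $D$, so it is toroidal, and outside the
exceptional locus it is the smooth space with coordinates $(x,u)$. An
equivariant projective toroidal resolution of it is a log resolution $Y'$
of $uf_d$, with a morphism $\rho:Y'\to Y$. Logarithmic forms pull back
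isomorphically under $\rho$. Hence the analogue of $\Ee$ on $Y'$ is
$\rho^*\Ee$.

\medskip
\noindent\emph{Claim.} For $0<s<1$ the higher direct images of
$\Oo_{Y'}(-\ceil{s\dv f_d})$ vanish, and
\[
 \rho_*\Oo_{Y'}(-\ceil{s\dv f_d})
 =\bigoplus_{j=0}^{d-1}u^j\,\Oo_Y\big(-Z(s,j/d)\big).
\]

The question is local on $Y$, where $\rho$ is a toric birational morphism
followed by a finite one. The divisor $s\dv f_d$ is a rational multiple
of a principal divisor, so the vanishing is Demazure's theorem for
$\mathbb Q$-divisors \cite[Theorem~9.3.5]{CLS}. If $\psi$ is a rational
function on $Y$, then $u^j\psi$ is a section exactly when
$\dv\psi+\frac jd\dv z\geq s\dv f$. This means
$\dv\psi\geq\ceil{s\dv f-\frac jd\dv z}=Z(s,j/d)$, and the claim follows.

\medskip
Let $W'$ be the sum of the components on which $s\dv f_d$ has an integer
coefficient. Apply the claim to $s$ and to $s+\epsilon$, and take the
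quotient. By the projection formula, $(-1)^pe_p(s,k/d)$ is the
$\zeta^k$-part of the equivariant Euler characteristic of
\[
 \Lambda^{n-1-p}\rho^*\Ee\otimes\Oo_{W'}(-\ceil{s\dv f_d}).
\]
Finally, apply (\ref{eq:res}) on $Y'$ to $f_d$ and the hyperplane $u=0$.
The last term of that sequence lives on the strict transform of $u=0$,
which the group fixes pointwise. It is built from forms and functions on
that divisor, so the group acts trivially on it, and its $\zeta^k$-part is
zero. By the equivariant form of (\ref{eq:steenbrink}), the first term
gives the multiplicity of $s+p$ in $\Sp_\beta(f)$. Hence
$\Sigma_\beta=\Sp_\beta(f)^\circ$.
\qed

\end{document}
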